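\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{booktabs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sT}{\mathsf{T}}

\title{Nondisplaceability of monotone Lagrangians with vanishing Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

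\begin{document}

\begin{abstract}
We show that the Fano manifold $\CP^2\times V$, where $V\subset\CP^{m+4}$ is the intersection of a quadric and a cubic and $m\ge4$ is even, contains a monotone Lagrangian $T^4\times S^m$ that is nondisplaceable although its Floer homology vanishes over every ring and for every local system. It is the product of the Chekanov torus and a sphere bundle over a Polterovich torus. The main idea is to let the local systems vary over a level set of the disk potential. The Floer complex stays acyclic, but its cycles form a vector bundle whose stable class is a Hamiltonian invariant, and we compute this class.
\end{abstract}

\maketitle

\section{Introduction}

Whether a Lagrangian submanifold can be moved off itself is one of the oldest questions in symplectic topology. For monotone Lagrangians the standard obstruction is the Floer homology of Oh \cite{Oh93}, or equivalently the quantum homology of Biran and Cornea \cite{BC09}. Its strength depends on the coefficients: Cho \cite{Cho08} twisted it by non-unitary line bundles, and Evans and Lekili \cite{EL15} used characteristic five to detect the Chiang Lagrangian. In the other direction, Oakley and Usher \cite{OU16} found displaceable monotone Lagrangians in projective spaces and quadrics, and Brendel and Piccirilli \cite{BP26a} found more. Oakley and Usher also showed that the quantum homology of their Lagrangian $L^P_{0,2}\subset\CP^3$ vanishes, and Lou and Zhang \cite{LoZ26} recently displaced it.

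We call $L\subset X$ \textit{displaceable} if some Hamiltonian diffeomorphism $\phi$ of $X$ satisfies
\[
\phi(L)\cap L=\varnothing .
\]
In the cases settled by these papers, a monotone Lagrangian is displaceable exactly when its Floer homology vanishes for all coefficients; see Table~\ref{tab:known}. This raises the question whether the same holds for every monotone Lagrangian in a closed simply connected symplectic manifold. Some hypothesis on $X$ is needed, as a contractible circle enclosing more than half of a two-torus shows.

\begin{table}[htbp]
\centering
\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{@{}llccl@{}}
\toprule
Lagrangian & Ambient manifold & Floer homology & & References\\
\midrule
$L^P_{0,1}$, $L^P_{1,1}$ & $\CP^2$, $\CP^3$ & nonzero & ND & \cite{CS10,OU16}\\
$L^Q_{1,1}$ & $Q^3$ & nonzero & ND & \cite{BP26b}\\
$L^P_{k,m}$, $k+m\ge3$ & $\CP^{k+m+1}$ & zero & D & \cite{OU16}\\
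$L^P_{0,2}$, $L^{Q,\mathrm{Ch}}_{1,2}$ & $\CP^3$, $Q^4$ & zero & D & \cite{LoZ26}\\
$T^4\times S^m$ & $\CP^2\times V$ & \textbf{zero} & \textbf{ND} & Theorem~\ref{thm:main}\\
\bottomrule
\end{tabular}
\medskip
\caption{Floer homology and displaceability of some monotone Lagrangians. D stands for displaceable and ND for nondisplaceable. ``Zero'' means zero for all coefficients.}
\label{tab:known}
\end{table}

Our first result answers the question in the negative.

\begin{theorem}\label{thm:main}
Let $m\ge4$ be even, let $V\subset\CP^{m+4}$ be a smooth intersection of a quadric and a cubic, and equip $X=\CP^2\times V$ with the monotone product of Fubini--Study forms. Then $X$ contains a monotone Lagrangian $L\cong T^4\times S^m$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The quantum homology of $L$ with coefficients in $\Z[H_2(X,L)]$ is zero. Moreover,
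\[
HF\bigl((L,E),(L',E')\bigr)=0
\]
for every monotone Lagrangian $L'\subset X$ and all local systems $E,E'$, of any rank and over any commutative ring, for which this group is defined.
\item $L$ is nondisplaceable. If $\phi$ is Hamiltonian and $\phi(L)$ is transverse to $L$, then they meet in at least $12$ points.
\end{enumerate}
\end{theorem}

As far as we know, these are the first nondisplaceable monotone Lagrangians in a closed simply connected manifold that Floer homology does not detect. Related phenomena are known without monotonicity. Tonkonog and Vianna \cite{TV18} found tori in $\CP^2$ whose Floer cohomology over the complex Novikov field vanishes and which cannot be displaced from the Clifford torus. Mak and Smith \cite{MS21} found nondisplaceable links with displaceable components.

When Floer homology vanishes, the next invariant to try is torsion, as in \cite{EG98,Sul02}. Fukaya's symplectic $s$-cobordism conjecture \cite{Fuk97} predicts, under suitable hypotheses, that torsion is the only further obstruction. Charette \cite[Section~1.3]{Cha15} asked about its monotone version: is a Lagrangian displaceable if its pearl complex is acyclic and has trivial Whitehead torsion? Our examples answer this as well.

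\begin{corollary}\label{cor:torsion}
The pearl complex over $\Z[H_2(X,L)]$ of the nondisplaceable Lagrangian in Theorem~\ref{thm:main} is acyclic, has stably free boundary modules, and has trivial Whitehead torsion.
\end{corollary}

Part (ii) of Theorem~\ref{thm:main} comes from a new obstruction, which is our second result. Floer homology detects critical points of the disk potential $W_L$. The new obstruction detects the topology of its regular level sets.

\begin{theorem}\label{thm:obstruction}
Let $L\cong T^\ell\times F$ be a monotone spin Lagrangian in a closed simply connected symplectic manifold, where $\ell\ge2$, $F$ is simply connected and $\chi(F)\neq0$. Let $S$ be a connected component of a level set of $W_L:(\C^*)^\ell\to\C$ that contains no critical point. If the intersection form on $H_{\ell-1}(S;\Q)$ is not identically zero, then $L$ is nondisplaceable, and every transverse Hamiltonian image of $L$ meets $L$ in at least $4(\ell-1)$ points.
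\end{theorem}

The hypothesis on $S$ fails for $S\times\C^*$, so the obstruction does not survive multiplication by the zero section of $T^*S^1$. We make no claim about stable displaceability.

\subsection{Floer bundles}

Let $X$ be closed and simply connected, and let $L\subset X$ be a closed, connected, oriented and spin Lagrangian. Assume that $L$ is monotone, so that $\omega=\frac a2\mu$ on $\pi_2(X,L)$ for some $a>0$. Choose a basis of $\Pi=H_1(L;\Z)/\text{torsion}\cong\Z^\ell$ and put $Y=\operatorname{Hom}(\Pi,\C^*)=(\C^*)^\ell$. The disk potential is
\[
W_L(u)=\sum_{\mu(\beta)=2}n_\beta\,u^{\partial\beta},\qquad u\in Y,
\]
where $n_\beta$ is the signed number of holomorphic disks in the class $\beta$ through a generic point of $L$. We write $\theta_j=u_j\,\partial/\partial u_j$.

Let $H$ be a Hamiltonian with $\phi^1_H(L)$ transverse to $L$; we call such $H$ nondegenerate. Put local systems $u,u'\in Y$ on the two ends of its chords. The Floer differential $D$ is then a matrix of Laurent polynomials in $(u,u')$ with square $W_L(u)-W_L(u')$. Let $S$ be a connected component of a level set of $W_L$ that contains no critical point, and let $A=\cO(S\times S)$. Over $A$ we obtain a $2$-periodic complex $C_*(H)$ of free modules, which turns out to be contractible.

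\begin{definition}
The \textbf{Floer bundle} of $H$ is the vector bundle on $S\times S$ given by
\[
\cZ_0(H)=\ker\bigl(D:C_0(H)\to C_{-1}(H)\bigr).
\]
\end{definition}

The ring $A$ is regular, so every finitely generated $A$-module has a class in the group $\widetilde K(A)=K_0(A)/\Z[A]$. Let $\cE$ be the local system on $L$ with fibre $A$ and monodromy $u^\sigma (u')^{-\sigma}$ along $\sigma\in\Pi$. Theorem~\ref{thm:obstruction} is a consequence of the following formula, which holds for all $L$ as above.

\begin{theorem}\label{thm:formula}
For every nondegenerate $H$,
\[
[\cZ_0(H)]=\sum_k(-1)^k\,k\,[H_k(L;\cE)]\in\widetilde K(A).
\]
In particular, the right hand side vanishes if $L$ is displaceable.
\end{theorem}

Three earlier ideas enter here. The Floer complex was treated as a matrix factorization of $W_L$ by Cho, Hong and Lau \cite{CHL19}. Charette \cite[Section~1.2]{Cha15} pointed out that the cycles of an acyclic periodic complex need not be stably free. Our use of the action filtration in place of a bifurcation analysis follows Abouzaid and Kragh \cite{AK18}.

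\subsection{Twisted Polterovich Lagrangians}\label{sec:twisted}

Fix an even integer $m\ge4$ and put $r=1/m$. We give lines in $\CP^{m+4}$ area $1$ and lines in $\CP^2$ area $3/m$. In the affine quadric
\[
\Sigma=\{x\in\C^3\mid x\cdot x=1\}
\]
consider the Polterovich torus \cite{AF08}, which is $L^Q_{0,1,r}$ in the notation of \cite{LoZ26}:
\[
P=\left\{\tfrac1{\sqrt{1-r^2}}\bigl((\sin\vartheta-ir\cos\vartheta)\,e,\ \cos\vartheta+ir\sin\vartheta\bigr)\ \middle|\ \vartheta\in\R/2\pi\Z,\ e\in S^1\subset\R^2\right\}.
\]
For $x\in\C^3$, define a quadratic form in $v=(y,w)\in\C^2\times\C^{m-1}$ by
\[
q_x(v)=y^\top B(x)\,y+w\cdot w,\qquad
B(x)=\begin{pmatrix}x_1+ix_2&ix_3\\ ix_3&x_1-ix_2\end{pmatrix}.
\]
Note that $\det B(x)=x\cdot x$. Where this is nonzero, put
\[
h_x(v)=y^*\bigl(B(x)^*B(x)\bigr)^{1/2}y+|w|^2 .
\]
By the Takagi factorization there are unitary coordinates in which $q_x=\sum s_jv_j^2$ and $h_x=\sum s_j|v_j|^2$ with all $s_j>0$. Hence $|q_x|\le h_x$, and the spaces $\xi_x=\{v\mid q_x(v)=h_x(v)\}$ form a real vector bundle $\xi$ of rank $m+1$ over $\Sigma$.

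\begin{definition}
For small $\epsilon>0$, let $U=\{(x,v)\mid x\in\Sigma,\ q_x(v)=\epsilon\}$. The \textbf{twisted Polterovich Lagrangian} is the $S^m$-bundle over $P$ given by
\[
K_0=\{(x,v)\in U\mid x\in P,\ v\in\xi_x\}.
\]
\end{definition}

The variety $U$ is cut out by a quadric and a cubic, and we transport $K_0$ to a monotone Lagrangian $K\cong T^2\times S^m$ in $V$. The potential of $P$ in $\Sigma$ is $u_3(u_4^{-1}+2+u_4)$. Since $w_2(\xi)\ne0$, the two middle disks acquire opposite signs upstairs, and
\[
W_K=u_3(u_4-u_4^{-1}).
\]
The same sign makes the symplectic homology of certain non-spin cotangent bundles vanish, as observed by Seidel and by Albers, Frauenfelder and Oancea \cite{AFO17}. The Lagrangian of Theorem~\ref{thm:main} is
\[
L=L^P_{0,1}\times K\subset\CP^2\times V,
\]
where $L^P_{0,1}$ is the Chekanov torus. The potential of $K$ has critical points only in characteristic two, while that of $L^P_{0,1}$ has none in characteristic two. So $L$ has no Floer homology. On the other hand, the level sets of the potential of $L^P_{0,1}$ have genus one, and we use this to verify the hypothesis of Theorem~\ref{thm:obstruction}.

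\section{Proof of main theorems}

We begin with a general Lagrangian $L$ as in Theorem~\ref{thm:formula} and recall its filtered Floer complex. Every chord $\gamma$ of $H$ has a capping $\hat\gamma$, with an action $\mathcal A_H(\hat\gamma)$ and an index $|\hat\gamma|\in\Z$. Recapping by $\beta$ changes these by $-\omega(\beta)$ and $-\mu(\beta)$. Thus the parity of $|\hat\gamma|$ depends only on $\gamma$. For each integer $k$ of this parity, the number
\[
\mathcal A_H(\gamma,k)=\mathcal A_H(\hat\gamma)+\tfrac a2\,(k-|\hat\gamma|)
\]
does not depend on the capping. Let $C_k(H)$ be the free module on the pairs $(\gamma,k)$, and define $\sT(\gamma,k)=(\gamma,k-2)$. The map $\sT$ is invertible and lowers the action by $a$.

We use the following standard facts; see \cite{Oh93,Oh96}, \cite[Section~2]{She16} for local systems and signs, and \cite{LeZ18} for the filtration. Almost complex structures are generic and are omitted from the notation.

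\begin{enumerate}[label=(F\arabic*)]
\item Counting strips, weighted by the holonomies of $u$ and $u'$ along their two sides, gives $D:C_k(H)\to C_{k-1}(H)$. Its entries lie in $\Z[u^{\pm1},u'^{\pm1}]$. It commutes with $\sT$, lowers the action, and satisfies
\begin{equation}\label{eq:curv}
D^2=\bigl(W_L(u)-W_L(u')\bigr)\,\sT .
\end{equation}
\item For nondegenerate $H,H'$ there are continuation maps in both directions that commute with $D$ and raise the action by at most $\|H-H'\|_{C^0}$. Their compositions are homotopic to the identity, by homotopies that raise the action by at most $2\|H-H'\|_{C^0}$.
\item For any $H$, the set $\operatorname{Spec}(H)=\{\mathcal A_H(\hat\gamma)\}+a\Z$ is closed and has measure zero. A compact interval that misses it also misses $\operatorname{Spec}(H')$ for all $H'$ that are $C^\infty$-close to $H$.
\item If $H$ is a sufficiently small extension of a Morse function on $L$, then the subquotient of $C_*(H)$ with actions in $(-a/2,a/2)$ has the homology of $L$ with coefficients in the local system $u/u'$.
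\end{enumerate}

From now on the coefficient ring is $A$, so that $D^2=0$. Let $C^{<c}_*(H)$ be the subcomplex spanned by the generators of action less than $c$, and let $M^c_k(H)$ be its homology.

\begin{proposition}\label{prop:contract}
For every $c\in\R\cup\{\infty\}$, the map $\sT:C^{<c}_*(H)\to C^{<c}_{*-2}(H)$ is null-homotopic. In particular, $C_*(H)$ is contractible.
\end{proposition}

\begin{proof}
We use the usual derivative argument for matrix factorizations. Before restricting to $S\times S$, let $D_j$ be obtained by applying $\theta_j$, in the variable $u$, to the entries of $D$. A zero entry stays zero, so $D_j$ lowers the action. Differentiating \eqref{eq:curv} gives
\begin{equation}\label{eq:derivative}
DD_j+D_jD=(\theta_jW_L)(u)\,\sT .
\end{equation}
Since $S$ contains no critical point, the Nullstellensatz gives $g_j\in\cO(S)$ with $\sum g_j\,\theta_jW_L=1$ on $S$. The required homotopy is $\sum g_j(u)D_j$.
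\end{proof}

It follows that the modules of cycles $\cZ_k(H)$ are projective, and that
\begin{equation}\label{eq:split}
C_k(H)\cong\cZ_k(H)\oplus\cZ_{k-1}(H),\qquad \cZ_k(H)\cong\cZ_{k-2}(H).
\end{equation}

\begin{proposition}\label{prop:invariance}
For every $c\in\R$, only finitely many $M^c_k(H)$ are nonzero, and
\begin{equation}\label{eq:euler}
[\cZ_0(H)]=\sum_k(-1)^k[M^c_k(H)]\in\widetilde K(A).
\end{equation}
This class is the same for all nondegenerate $H$.
\end{proposition}

\begin{proof}
There are finitely many chords, so $C^{<c}_k=0$ for $k\gg0$ and $C^{<c}_k=C_k$ for $k\ll0$. Choose an even $k_0$ with $C^{<c}_k=C_k$ for all $k\le k_0+1$. As $C_*$ is exact, the bounded complex
\[
\cdots\longrightarrow C^{<c}_{k_0+2}\longrightarrow C^{<c}_{k_0+1}\longrightarrow\cZ_{k_0}\longrightarrow0
\]
has homology $M^c_*$. All its terms except $\cZ_{k_0}\cong\cZ_0$ are free. Taking Euler characteristics gives \eqref{eq:euler}.

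Now let $H_0$ be any Hamiltonian, possibly degenerate. By (F3) there are $c\in\R$, $\delta>0$ and a $C^\infty$-neighbourhood $\mathcal U$ of $H_0$ such that all $H\in\mathcal U$ satisfy
\[
\|H-H_0\|_{C^0}<\delta,\qquad \operatorname{Spec}(H)\cap[c-4\delta,c+4\delta]=\varnothing .
\]
For nondegenerate $H,H'\in\mathcal U$, the maps and homotopies in (F2) preserve the subcomplexes $C^{<c}_*$. Hence $M^c_k(H)\cong M^c_k(H')$ for all $k$, and \eqref{eq:euler} gives $[\cZ_0(H)]=[\cZ_0(H')]$. The space of Hamiltonians is connected and the nondegenerate ones are dense, so the class is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
By Proposition~\ref{prop:invariance} we may take $H$ as in (F4). Put $M_k=M^{a/2}_k(H)$. The map $\sT$ identifies $C^{<a/2}_{k+2}$ with $C^{<-a/2}_k$, so there is a long exact sequence
\[
\cdots\longrightarrow M_{k+2}\xrightarrow{\ \sT\ }M_k\longrightarrow H_k(L;\cE)\longrightarrow M_{k+1}\xrightarrow{\ \sT\ }M_{k-1}\longrightarrow\cdots .
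\]
The maps $\sT$ vanish by Proposition~\ref{prop:contract}. Therefore $[H_k(L;\cE)]=[M_k]+[M_{k+1}]$, and
\[
\sum_k(-1)^kk\,[H_k(L;\cE)]=\sum_k(-1)^k\bigl(k-(k-1)\bigr)[M_k]=[\cZ_0(H)].
\]
If $H$ displaces $L$, then $H$ has no chords and $\cZ_0(H)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
Let $f\in\cO(Y)$ be a reduced equation of $S$, and let $\Delta_Y\subset Y\times Y$ and $\Delta\subset S\times S$ be the diagonals. The homology $H_*(T^\ell;\cE)$ is the Koszul homology of the elements $u_j/u_j'-1$ of $A$. These form a regular sequence in $\cO(Y\times Y)$ that defines $\Delta_Y$, so
\[
H_k(T^\ell;\cE)=\operatorname{Tor}_k^{\cO(Y\times Y)}\bigl(\cO_{\Delta_Y},A\bigr).
\]
Resolving $A$ by the Koszul complex of $(f(u),f(u'))$ identifies this with the Koszul homology of the pair $(f,f)$ in $\cO(Y)$. It is $\cO_\Delta$ for $k=0,1$ and zero otherwise. If $b_k$ are the Betti numbers of $F$, the K\"unneth formula gives $[H_k(L;\cE)]=(b_k+b_{k-1})[\cO_\Delta]$. By Theorem~\ref{thm:formula} and \eqref{eq:split},
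\[
[\cZ_0(H)]=-\chi(F)\,[\cO_\Delta],\qquad [\cZ_1(H)]=\chi(F)\,[\cO_\Delta].
\]
Put $d=\ell-1$, which is the codimension of $\Delta$. The Chern classes of $\cO_\Delta$ vanish in degrees $1,\dots,d-1$, and $c_d(\cO_\Delta)=(-1)^{d-1}(d-1)!\,[\Delta]$ by \cite[Example~15.3.1]{Ful98}. So for $\Gamma,\Gamma'\in H_d(S;\Q)$ and $k=0,1$ we have
\[
\bigl\langle c_d(\cZ_k(H)),\Gamma\times\Gamma'\bigr\rangle=\pm(d-1)!\,\chi(F)\;\Gamma\cdot\Gamma' .
\]
By hypothesis this is nonzero for some $\Gamma,\Gamma'$. Hence $\cZ_0(H)$ and $\cZ_1(H)$ both have rank at least $d$. By \eqref{eq:split}, the number of chords is $\operatorname{rk}C_0+\operatorname{rk}C_1\ge4d$. In particular it is never zero.
\end{proof}

We now turn to the example and use the notation of Section~\ref{sec:twisted}. Regard $(x,v)$ as affine coordinates on $\{z_0\ne0\}\subset\CP^{m+4}$. Normalize $d^c$ so that the Fubini--Study form is $dd^c\varphi_0$, where $\varphi_0=\log(1+|x|^2+|v|^2)$. On $P$ we have
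\begin{equation}\label{eq:P}
d^c\log(1+|x|^2)=\frac r{2\pi}\,d\vartheta,\qquad |x|^2=\frac{1+r^2}{1-r^2}<2 .
\end{equation}
Thus $P\times0$ lies in the ball $\mathbb B=\{|x|^2+|v|^2<2\}$. Let $\pi:U\to\Sigma$ be the projection, which is a holomorphic submersion.

\begin{lemma}\label{lem:kahler}
There is a K\"ahler form $\Omega$ on $\CP^{m+4}$, cohomologous to the Fubini--Study form and equal to it outside $\mathbb B$, with the following property. For small $\epsilon$, the submanifold $K_0\subset(U,\Omega)$ is Lagrangian and lies in $\mathbb B$, and every disk in $(U,K_0)$ has the same area as its projection to $(\Sigma,P)$.
\end{lemma}

\begin{proof}
Put $\varphi_1=\log(1+|x|^2)+h_x(v)$ and $\psi=\varphi_1-\varphi_0$. Near $P\times0$ the function $\varphi_1$ is strictly plurisubharmonic, and $\psi=O(|v|^2)$. Let $\rho(x)$ be a cutoff function, equal to $1$ near $P$ and supported close to $P$. For $\eta>0$, choose $b:[0,\infty)\to[0,1]$, equal to $1$ near $0$ and supported in $[0,\eta)$, with $|tb'(t)|+|t^2b''(t)|\le\eta$. Set $\kappa=\rho(x)b(|v|)$ and $\varphi=\varphi_0+\kappa\psi$. Then
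\[
dd^c\varphi=(1-\kappa)\,dd^c\varphi_0+\kappa\,dd^c\varphi_1+O(\eta),
\]
so $\Omega=dd^c\varphi$ is K\"ahler for small $\eta$.

For small $\epsilon$ we have $K_0\subset\mathbb B$ and $\varphi=\varphi_1$ near $K_0$. On $U$ we have $h\ge|q|=\epsilon$, with equality on $K_0$. So the differential of $h|_U$ vanishes at the points of $K_0$, and so does $d^c(h|_U)$. By \eqref{eq:P}, the primitive $d^c\varphi$ restricts on $K_0$ to the closed form $\pi^*\bigl(\frac r{2\pi}d\vartheta\bigr)$. The remaining claims follow from this and Stokes' theorem.
\end{proof}

\begin{lemma}\label{lem:RH}
Let $G\to\DD$ be a holomorphic vector bundle of rank $k$ over the closed disk, with a holomorphic nondegenerate quadratic form $q$. Let $G_\R\subset G|_{\partial\DD}$ be a real subbundle of rank $k$ on which $q$ is real and positive definite. Then $(G,G_\R)$ has Maslov index zero and its Cauchy--Riemann operator is surjective. Evaluation at any boundary point maps the kernel isomorphically onto the fibre of $G_\R$, and $q(v)$ is constant for every $v$ in the kernel.
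\end{lemma}

\begin{proof}
The discriminant of $q$ trivializes $(\det G)^{\otimes2}$ compatibly with $G_\R$. So the Maslov index is zero and the Fredholm index is $k$. For $v$ in the kernel, $q(v)$ is holomorphic and real on $\partial\DD$, hence constant. If $v$ vanishes at one boundary point, then $q(v)=0$. By positivity $v$ vanishes on all of $\partial\DD$, and so $v=0$. Thus evaluation is injective and the kernel has dimension at most $k$. Since the index is $k$, the kernel has dimension exactly $k$ and the cokernel is zero.
\end{proof}

\begin{proposition}\label{prop:local}
The Lagrangian $K_0$ is diffeomorphic to $T^2\times S^m$, and every disk in $(U,K_0)$ has area $\mu/2m$. All holomorphic disks of Maslov index $2$ are regular. For a suitable spin structure and basis of $H_1(K_0)$, their count is $u_3(u_4-u_4^{-1})$.
\end{proposition}

\begin{proof}
\emph{Disks in $\Sigma$.} We first recall the well-known count for $P$; see \cite{Aur09,FOOO12}. With $\alpha=x_1+ix_2$ and $\alpha'=x_1-ix_2$ we have
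\[
\Sigma=\{\alpha\alpha'=1-x_3^2\},\qquad P=\{|\alpha|=|\alpha'|,\ x_3\in\mathcal C\},
\]
where $\mathcal C$ is an ellipse with foci $\pm1$. The holomorphic volume form $d\alpha\wedge dx_3/\alpha$ shows that the Maslov index of a disk is twice the winding number of $x_3$ along its boundary. By \eqref{eq:P}, the area is $r$ times this winding number.

On a holomorphic disk of index $2$, the function $x_3$ is therefore a biholomorphism onto the interior of $\mathcal C$. At each of the points $x_3=\pm1$ exactly one of $\alpha,\alpha'$ vanishes. The set $I\subset\{1,-1\}$ of zeros of $\alpha$ determines the disk up to reparametrization and the rotation $(\alpha,\alpha')\mapsto(e^{it}\alpha,e^{-it}\alpha')$. This gives four classes $\beta_I$, each with one disk through every point of $P$. These disks are regular, because the linearized operator is an extension of rank one operators of Maslov indices $0$ and $2$. For the standard spin structure each counts with sign $+1$, and in a suitable basis its monomial is $u_3u_4^{|I|-1}$.

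The group $H_2(\Sigma)\cong\Z$ is generated by $S^2=\Sigma\cap\R^3$. The curve $\{\alpha=0,\ x_3=1\}$ misses $P$ and meets $S^2$ once, transversally. Intersecting with this curve shows that $[P]=0$ in $H_2(\Sigma)$, and that in $H_2(\Sigma,P)$
\begin{equation}\label{eq:relations}
\beta_{\{1\}}-\beta_{\{-1\}}=\pm[S^2],\qquad
\beta_\varnothing+\beta_{\{1,-1\}}=\beta_{\{1\}}+\beta_{\{-1\}} .
\end{equation}

\emph{The bundle $\xi$.} The map $x\mapsto B(x)$ identifies $S^2$ with the set of symmetric matrices in $SU(2)$. This set is the base of the Hopf fibration $g\mapsto g^\top g$, $g\in SU(2)$, whose fibres are the cosets $SO(2)g$. The fibre of $\xi$ over $g^\top g$ is $g^{-1}\R^2\oplus\R^{m-1}$. The first summand is the associated plane bundle, which has Euler number $\pm1$. Hence $\langle w_2(\xi),[S^2]\rangle\neq0$.

On the other hand, $\xi$ is orientable and $[P]=0$, so $\xi|_P$ is trivial. Fix a trivialization. It identifies $K_0$ with $P\times S^m$ and gives $K_0$ a product spin structure. The relative class $w_2$ defines a homomorphism $\sigma:H_2(\Sigma,P)\to\{\pm1\}$ with $\sigma([S^2])=-1$. For a disk, $\sigma=1$ exactly when the trivialization along its boundary extends over it.

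\emph{Disks in $U$.} The vertical tangent space of $\pi$ at $(x,v)$ is the $q_x$-orthogonal complement of $v$. The form $q_x$ is nondegenerate on it, and positive definite on the part tangent to $K_0$. So the vertical Maslov index of every disk is zero, and $\pi$ preserves Maslov indices. With Lemma~\ref{lem:kahler} this gives the area $r\mu/2=\mu/2m$.

Let $x:\DD\to\Sigma$ be a holomorphic disk with boundary on $P$. Apply Lemma~\ref{lem:RH} to the bundle $\C^{m+1}$ with the form $q_{x(\zeta)}$ and the boundary condition $\xi$. It shows that the disk has exactly one holomorphic lift to $(U,K_0)$ through each point of $K_0$ above $x(1)$. Applied to the vertical tangent bundle, the lemma shows that the lifts of a regular disk are regular.

It remains to find the signs. The kernel in the first application of Lemma~\ref{lem:RH} contains a $q$-orthonormal frame of $\C^{m+1}=\xi\otimes\C$ over $\DD$ that lies in $\xi$ along $\partial\DD$. The inclusion $O(m+1)\subset O(m+1,\C)$ is a homotopy equivalence, so the boundary values of this frame extend to a frame of $\xi$ over $\DD$. For the spin structure along $\partial\DD$ given by this frame, the vertical kernel is oriented by evaluation at a boundary point. For the other spin structure it has the opposite orientation \cite[Section~8.1]{FOOO09}, \cite{Cho04}. Hence, up to one overall sign, the lift of the disk in class $\beta_I$ counts with sign $\sigma(\beta_I)$. By \eqref{eq:relations},
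\[
\sigma(\beta_{\{1\}})=-\sigma(\beta_{\{-1\}}),\qquad
\sigma(\beta_\varnothing)=-\sigma(\beta_{\{1,-1\}}).
\]
The count is therefore $\pm u_3(u_4-u_4^{-1})$, and a change of spin structure makes the sign positive.
\end{proof}

\begin{proposition}\label{prop:global}
The manifold $V$ contains a monotone Lagrangian $K\cong T^2\times S^m$ with $a=1/m$ and $W_K=u_3(u_4-u_4^{-1})$.
\end{proposition}

\begin{proof}
The variety $U$ is the affine part of
\[
V_0=\{x\cdot x=z_0^2,\ \ y^\top B(x)y+z_0\,w\cdot w=\epsilon z_0^3\}\subset\CP^{m+4},
\]
and the two equations are transverse along $U$. By Bertini's theorem we can perturb them in a one-parameter family so that the resulting varieties $V_s$ are smooth complete intersections for small $s>0$. By Moser's argument, $(V_s,\Omega)$ is symplectomorphic to $V$. The Lefschetz theorem and adjunction show that $V_s$ is simply connected, and that $H_2(V_s)\cong\Z$ is generated by a class of area $1$ and Chern number $m$.

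Let $U'=U\cap\{|x|^2+|v|^2<3\}$. For small $s$, symplectic parallel transport gives symplectic embeddings $\Phi_s:U'\to V_s$. They converge smoothly to the inclusion as $s\to0$, and their images contain $V_s\cap\overline{\mathbb B}$. Put $K=\Phi_s(K_0)\subset\mathbb B$. The disks of Proposition~\ref{prop:local} lie in $\mathbb B$ by the maximum principle, and their boundaries generate $H_1(K_0)$. Their images under $\Phi_s$, together with $H_2(V_s)$, thus generate $H_2(V_s,K)$. Each of these generators has area $\mu/2m$, so $K$ is monotone with $a=1/m$.

We claim that every holomorphic disk of Maslov index $2$ in $(V_s,K)$ lies in $\mathbb B$. Suppose first that it passes through a point $p$ of the hyperplane $\{z_0=0\}$. With $\|p\|=1$, consider the Fubini--Study ball
\[
\bigl\{[z]\ \big|\ |\langle z,p\rangle|^2>\tfrac23\|z\|^2\bigr\},
\]
which has capacity $1/3$. On this ball $|z_0|^2<\frac13\|z\|^2$, so it is disjoint from $\mathbb B$. It therefore misses $K$, and $\Omega$ is the Fubini--Study form on it. By Lelong's inequality the disk has area at least $1/3$. This is impossible, since its area is $1/m\le1/4$. So the disk lies in $\C^{m+4}$, and the maximum principle proves the claim.

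Hence $W_K$ counts disks in a fixed compact subset of $U'$ with boundary on $K_0$. They are holomorphic for the pullback under $\Phi_s$ of the complex structure of $V_s$, which converges to that of $U$. These disks have the least positive area, so no bubbling occurs as $s\to0$, and the limiting disks are regular by Proposition~\ref{prop:local}. By Gromov compactness and the implicit function theorem, for small $s$ they are regular and have the same count as in that proposition.
\end{proof}

The Chekanov torus $L^P_{0,1}\subset\CP^2$ is monotone, with $a=1/m$ in our normalization. By \cite[Section~5]{Aur07} its potential is
\[
W_1=u_1+\frac{(1+u_2)^2}{u_1^2u_2}.
\]
The potential of a product is the sum of the potentials. So $L=L^P_{0,1}\times K\cong T^4\times S^m$ is monotone and
\begin{equation}\label{eq:W}
W_L=u_1+\frac{(1+u_2)^2}{u_1^2u_2}+u_3\bigl(u_4-u_4^{-1}\bigr).
\end{equation}

\begin{proposition}\label{prop:form}
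The level set $S=W_L^{-1}(1)$ is connected, and the intersection form on $H_3(S;\Q)$ is not zero.
\end{proposition}

\begin{proof}
Let $Y_1=(\C^*)^2$ and $R=W_1^{-1}(1)\subset Y_1$. The critical values of $W_1$ are the cube roots of $27$, so $R$ is smooth. Its equation is
\[
u_2^2+(2+u_1^3-u_1^2)\,u_2+1=0,
\]
with discriminant $u_1^2(u_1-1)(u_1^3-u_1^2+4)$. The last two factors have four distinct roots, so $R$ is a punctured connected curve of genus one. It has two punctures over $u_1=\infty$, where $u_2\sim-u_1^{\pm3}$. Loops around them represent $\pm(1,3)$ and $\pm(1,-3)$ in $H_1(Y_1)$, so they span $H_1(Y_1;\Q)$. They also pair trivially with every class in $H_1(R)$. Starting from two cycles with nonzero intersection number and adding rational multiples of these loops, we obtain
\[
\gamma,\gamma'\in\ker\bigl(H_1(R;\Q)\to H_1(Y_1;\Q)\bigr),\qquad\gamma\cdot\gamma'\ne0 .
\]

On $Y_1\times\C^*$ put $f=1-W_1$ and $g=u_4-u_4^{-1}$, and let
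\[
N=\{\zeta_1g=\zeta_0f\}\subset Y_1\times\C^*\times\CP^1 .
\]
This is the blow-up of $Y_1\times\C^*$ along the smooth curve $R\times\{\pm1\}$. Setting $u_3=\zeta_1/\zeta_0$ identifies $S$ with the complement in $N$ of the two disjoint smooth divisors
\[
N_0=\{\zeta_1=0\}\cong R\times\C^*,\qquad N_\infty=\{\zeta_0=0\}\cong Y_1\times\{\pm1\}.
\]
In particular $S$ is connected. With rational coefficients we have the exact Gysin sequence
\[
H_3(S)\longrightarrow H_3(N)\longrightarrow H_1(N_0)\oplus H_1(N_\infty),
\]
where the second map is intersection with the divisors. Consider the class
\[
\Gamma=\gamma\times\{1\}\times\CP^1-\gamma\times\{-1\}\times\CP^1\in H_3(N).
\]
Its intersection with $N_0$ is $\gamma\times\{1\}-\gamma\times\{-1\}$, which is zero in $H_1(R\times\C^*)$. Its intersection with $N_\infty$ is $(\gamma,-\gamma)\in H_1(Y_1)^2$, which is zero by the choice of $\gamma$. So $\Gamma$ comes from $H_3(S)$, and so does the class $\Gamma'$ built in the same way from $\gamma'$.

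The two exceptional divisors $R\times\{\pm1\}\times\CP^1$ are disjoint, and the normal bundle of each has degree $-1$ on $\CP^1$. They contribute equally to the intersection number, so
\[
\Gamma\cdot\Gamma'=\pm2\,\gamma\cdot\gamma'\ne0 .
\]
Since $S$ is open in $N$, the lifts of $\Gamma$ and $\Gamma'$ to $S$ have the same intersection number.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $G=(1+u_2)^2/(u_1^2u_2)$. From \eqref{eq:W} we get $\theta_1W_L=u_1-2G$ and $(\theta_3+\theta_4)W_L=2u_3u_4$. Therefore, in the ring of Laurent polynomials over $\Z$,
\begin{equation}\label{eq:unit}
1=\frac1{u_1}\,\theta_1W_L+\frac G{u_1u_3u_4}\,(\theta_3+\theta_4)W_L .
\end{equation}

For (i), note that $H_2(\CP^2)$ and $H_2(V)$ are infinite cyclic. So in each factor a relative class of Maslov index $2$ is determined by its boundary. Consequently $\widehat W=\sum n_\beta e^\beta\in\Z[H_2(X,L)]$ is obtained from the expansion of \eqref{eq:W} by replacing each monomial with a single unit $e^\beta$. Then \eqref{eq:unit} holds for $\widehat W$ as well, where $\theta_je^\beta=(\partial\beta)_j\,e^\beta$. Oh's spectral sequence for the quantum homology of $L$ is multiplicative, and its first differential sends the $j$-th basis vector of $H^1(L)$ to $\pm\theta_j\widehat W$ times the unit \cite[Section~3.3]{BC12}. So the unit is a boundary, and the quantum homology over $\Z[H_2(X,L)]$ vanishes.

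Next let $(L',E')$ be as in the statement, over a commutative ring $\Bbbk$. Give $L$ the universal local system $\Bbbk[u^{\pm1}]=\Bbbk[\pi_1(L)]$ and form the Floer differential $D$ of the pair, with the Novikov variable set to $1$. Then $D^2$ is the difference of $W_L(u)$ and an operator that counts disks on $L'$ and does not involve $u$. As in \eqref{eq:derivative}, we get $DD_j+D_jD=\theta_jW_L$. By \eqref{eq:unit} there is a $\Bbbk[u^{\pm1}]$-linear operator $Q$ with $DQ+QD=1$. Every local system $E$ on $L$ is a $\Bbbk[u^{\pm1}]$-module, and the Floer complex of $(L,E)$ and $(L',E')$ is obtained by a change of coefficients to this module. Thus $Q$ contracts it. The same argument applies if the Novikov variable is retained and inverted. This proves (i).

For (ii), the identity \eqref{eq:unit} shows that $W_L$ has no critical points. The sphere $S^m$ is simply connected and has Euler characteristic $2$. By Proposition~\ref{prop:form}, Theorem~\ref{thm:obstruction} applies to $S=W_L^{-1}(1)$ with $\ell=4$. Hence $L$ is nondisplaceable, and it meets each transverse Hamiltonian image in at least $12$ points.
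\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torsion}]
The group $H^2(X;\R)$ is spanned by the symplectic forms of the two factors, and both vanish on $L$. So $H_2(L)\to H_2(X)\cong\Z^2$ is zero, and $H_2(X,L)\cong\Z^6$. The pearl complex is acyclic by Theorem~\ref{thm:main}. It is a periodic complex of finitely generated free modules over $\Z[\Z^6]$, a ring of finite global dimension, so its boundary modules are projective. By Bass, Heller and Swan \cite{BHS64}, the reduced projective class group and the Whitehead group of $\Z^6$ are both zero. So the boundary modules are stably free and the torsion is trivial.
\end{proof}

\begin{thebibliography}{FOOO12}

\bibitem[AF08]{AF08} P.~Albers and U.~Frauenfelder. A nondisplaceable Lagrangian torus in $T^*S^2$. \emph{Comm. Pure Appl. Math.}, 61:1046--1051, 2008.

\bibitem[AFO17]{AFO17} P.~Albers, U.~Frauenfelder and A.~Oancea. Local systems on the free loop space and finiteness of the Hofer--Zehnder capacity. \emph{Math. Ann.}, 367:1403--1428, 2017.

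\bibitem[AK18]{AK18} M.~Abouzaid and T.~Kragh. Simple homotopy equivalence of nearby Lagrangians. \emph{Acta Math.}, 220:207--237, 2018.

\bibitem[Aur07]{Aur07} D.~Auroux. Mirror symmetry and T-duality in the complement of an anticanonical divisor. \emph{J. G\"okova Geom. Topol.}, 1:51--91, 2007.

\bibitem[Aur09]{Aur09} D.~Auroux. Special Lagrangian fibrations, wall-crossing, and mirror symmetry. \emph{Surv. Differ. Geom.}, 13:1--47, 2009.

\bibitem[BC09]{BC09} P.~Biran and O.~Cornea. Rigidity and uniruling for Lagrangian submanifolds. \emph{Geom. Topol.}, 13:2881--2989, 2009.

\bibitem[BC12]{BC12} P.~Biran and O.~Cornea. Lagrangian topology and enumerative geometry. \emph{Geom. Topol.}, 16:963--1052, 2012.

\bibitem[BHS64]{BHS64} H.~Bass, A.~Heller and R.~G.~Swan. The Whitehead group of a polynomial extension. \emph{Publ. Math. IH\'ES}, 22:61--79, 1964.

\bibitem[BP26a]{BP26a} J.~Brendel and A.~Piccirilli. On Lagrangians of Oakley--Usher type. arXiv:2607.15136, 2026.

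\bibitem[BP26b]{BP26b} J.~Brendel and A.~Piccirilli. Lagrangian tori in the three-dimensional quadric and mirror symmetry. arXiv:2611.10108, 2026.

\bibitem[Cha15]{Cha15} F.~Charette. Quantum Reidemeister torsion, open Gromov--Witten invariants and a spectral sequence of Oh. arXiv:1503.00460, 2015.

\bibitem[CHL19]{CHL19} C.-H.~Cho, H.~Hong and S.-C.~Lau. Localized mirror functor constructed from a Lagrangian torus. \emph{J. Geom. Phys.}, 136:284--320, 2019.

\bibitem[Cho04]{Cho04} C.-H.~Cho. Holomorphic discs, spin structures, and Floer cohomology of the Clifford torus. \emph{Int. Math. Res. Not.}, 2004(35):1803--1843, 2004.

\bibitem[Cho08]{Cho08} C.-H.~Cho. Non-displaceable Lagrangian submanifolds and Floer cohomology with non-unitary line bundle. \emph{J. Geom. Phys.}, 58:1465--1476, 2008.

\bibitem[CS10]{CS10} Yu.~Chekanov and F.~Schlenk. Notes on monotone Lagrangian twist tori. \emph{Electron. Res. Announc. Math. Sci.}, 17:104--121, 2010.

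\bibitem[EG98]{EG98} Y.~Eliashberg and M.~Gromov. Lagrangian intersection theory: finite-dimensional approach. \emph{Amer. Math. Soc. Transl. Ser. 2}, 186:27--118, 1998.

\bibitem[EL15]{EL15} J.~D.~Evans and Y.~Lekili. Floer cohomology of the Chiang Lagrangian. \emph{Selecta Math.}, 21:1361--1404, 2015.

\bibitem[FOOO09]{FOOO09} K.~Fukaya, Y.-G.~Oh, H.~Ohta and K.~Ono. \emph{Lagrangian intersection Floer theory: anomaly and obstruction}. AMS/IP Stud. Adv. Math. 46, 2009.

\bibitem[FOOO12]{FOOO12} K.~Fukaya, Y.-G.~Oh, H.~Ohta and K.~Ono. Toric degeneration and nondisplaceable Lagrangian tori in $S^2\times S^2$. \emph{Int. Math. Res. Not.}, 2012(13):2942--2993, 2012.

\bibitem[Fuk97]{Fuk97} K.~Fukaya. The symplectic $s$-cobordism conjecture: a summary. In \emph{Geometry and physics (Aarhus, 1995)}, pages 209--219. Dekker, 1997.

\bibitem[Ful98]{Ful98} W.~Fulton. \emph{Intersection theory}. Springer, second edition, 1998.

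\bibitem[LeZ18]{LeZ18} R.~Leclercq and F.~Zapolsky. Spectral invariants for monotone Lagrangians. \emph{J. Topol. Anal.}, 10:627--700, 2018.

\bibitem[LoZ26]{LoZ26} H.~Lou and S.~Zhang. Displaceability of monotone Lagrangians in $\CP^3(\sqrt2)$ and $Q^4(\sqrt2)$. arXiv:2611.25699, 2026.

\bibitem[MS21]{MS21} C.~Y.~Mak and I.~Smith. Non-displaceable Lagrangian links in four-manifolds. \emph{Geom. Funct. Anal.}, 31:438--481, 2021.

\bibitem[Oh93]{Oh93} Y.-G.~Oh. Floer cohomology of Lagrangian intersections and pseudo-holomorphic disks I. \emph{Comm. Pure Appl. Math.}, 46:949--993, 1993. Addendum, 48:1299--1302, 1995.

\bibitem[Oh96]{Oh96} Y.-G.~Oh. Floer cohomology, spectral sequences, and the Maslov class of Lagrangian embeddings. \emph{Int. Math. Res. Not.}, 1996(7):305--346, 1996.

\bibitem[OU16]{OU16} J.~Oakley and M.~Usher. On certain Lagrangian submanifolds of $S^2\times S^2$ and $\CP^n$. \emph{Algebr. Geom. Topol.}, 16:149--209, 2016.

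\bibitem[She16]{She16} N.~Sheridan. On the Fukaya category of a Fano hypersurface in projective space. \emph{Publ. Math. IH\'ES}, 124:165--317, 2016.

\bibitem[Sul02]{Sul02} M.~G.~Sullivan. $K$-theoretic invariants for Floer homology. \emph{Geom. Funct. Anal.}, 12:810--872, 2002.

\bibitem[TV18]{TV18} D.~Tonkonog and R.~Vianna. Low-area Floer theory and non-displaceability. \emph{J. Symplectic Geom.}, 16:1409--1454, 2018.

\end{thebibliography}

\end{document}
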